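\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\calH}{\mathcal{H}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Cocycles, random walks, and a gap at $n^{c\log n}$\\ in the growth of groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $B_S(n)$ be the ball of radius $n$ in a group $G$ with a finite
symmetric generating set $S$. We prove that there is a universal
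constant $c>0$ such that if $|B_S(n)|\le n^{c\log n}$ for a single
$n>1$, then $G$ is virtually nilpotent. Shalom and Tao~\cite{ST10}
obtained this conclusion from the hypothesis
$|B_S(n)|\le n^{c(\log\log n)^c}$. The proof rests on a determinant
inequality for the image of the random walk under an equivariant map
into Hilbert space. It follows that if $G$ is not virtually nilpotent
then, for large $t$, the return probability of the simple random walk
at time $t$ is at most $t^{-c\log t}$ and its entropy is at least
$c(\log t)^2$. We also show, without the classification of finite
simple groups, that every Cayley graph of a non-Abelian finite simple
group $G$ has diameter at most $\exp\big(C\sqrt{\log |G|}\big)$.
\end{abstract}

\section{Introduction}

Throughout, $G$ is a group with identity $e$ and $S$ is a finite
symmetric set that generates it. We write $|x|=|x|_S$ for the word
length of $x\in G$, and $B_S(R)\coloneqq\{x\in G:\ |x|_S\le R\}$ for
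real $R\ge 0$. Gromov's theorem~\cite{Gro81} asserts that if
$|B_S(R)|$ is bounded by a polynomial in $R$ then $G$ is virtually
nilpotent. Groups whose growth is neither polynomial nor exponential
were found by Grigorchuk~\cite{Gri84}, and it has been asked ever
since how slowly a group that is not virtually nilpotent can grow.
Grigorchuk's {\em Gap Conjecture}~\cite{Gri91} predicts growth at
least $\exp(\sqrt R)$ or, in a weaker form, at least $\exp(R^\beta)$
for a universal $\beta>0$. Bounds of this type are known for
residually nilpotent groups~\cite{Gri89,LM91} and for residually
solvable groups~\cite{Wil11}. See~\cite{EMST26,Gri26} for recent work
on special classes of groups and on reductions of the conjecture.

Far less is known for arbitrary groups. By making Kleiner's
proof~\cite{Kle10} of Gromov's theorem effective, Shalom and
Tao~\cite{ST10} showed that $G$ is virtually nilpotent as soon as
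\begin{equation}\label{eq:ST}
|B_S(R)|\le R^{c(\log\log R)^c}
\end{equation}
for one $R>1/c$, where $c>0$ is a small universal constant. To the
best of our knowledge this is the strongest general result to date.
Our main theorem improves the exponent in~\eqref{eq:ST} by more than
an exponential.

\begin{thm}\label{thm:main}
There is a universal constant $c>0$ such that if
\begin{equation}\label{eq:main}
|B_S(R)|\le R^{c\log R}
\end{equation}
for some $R>1$, then $G$ is virtually nilpotent.
\end{thm}

Equivalently, the bound $|B_S(R)|\le R^d$ at a single scale
$R\ge e^{Cd}$ forces virtual nilpotence. The scale required
in~\cite{ST10} is $\exp(\exp(Cd^C))$. The constant $c$ is effective,
and depends neither on $G$ nor on $|S|$. Theorem~\ref{thm:main} falls
short of the Gap Conjecture; the step that is responsible for the
exponent $\log R$ is identified in Section~\ref{sec:open}.

On a virtually nilpotent group the return probability of the simple
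random walk decays at most polynomially and its entropy is
$O(\log t)$. Theorem~\ref{thm:main} produces a gap above these rates.

\begin{cor}\label{cor:walk}
There are universal constants $c,C>0$ with the following property. If
$G$ is not virtually nilpotent and $\{X_t\}_{t=0}^\infty$ is the simple
random walk determined by $S$, then
$$
t\ge C|S|^2\implies \max_{x\in G}\Pr[X_t=x]\le t^{-c\log t}.
$$
In particular, for such $t$ the entropy of $X_t$ is at least
$c(\log t)^2$.
\end{cor}

The proof of Theorem~\ref{thm:main} also gives information on finite
groups. Write $\diam_S(G)\coloneqq\max_{x\in G}|x|_S$.

\begin{thm}\label{thm:simple}
There are universal constants $c,C>0$ such that if $G$ is a
non-Abelian finite simple group and $R>1$, then either
$|B_S(R)|>R^{c\log R}$ or $B_S(R^2)=G$. Consequently, for every
generating set $S$,
\begin{equation}\label{eq:diam}
\diam_S(G)\le \exp\left(C\sqrt{\log|G|}\right).
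\end{equation}
\end{thm}

Babai's conjecture (see~\cite{BS92}) predicts the bound
$(\log|G|)^{C}$. Without using the classification of finite simple
groups, Breuillard and Tointon~\cite{BT16} derived
$\diam_S(G)\le |G|^{o(1)}$ from the structure theorem for approximate
groups~\cite{BGT12}, with an ineffective $o(1)$. Our proof does not use
the classification either. Much better estimates than~\eqref{eq:diam}
hold for alternating groups~\cite{HS14} and for groups of Lie type of
bounded rank~\cite{BGT11,PS16}. For classical groups of rank $n$ over
the field with $q$ elements, however, \eqref{eq:diam} reads
$\exp\big(O(n\sqrt{\log q})\big)$, which improves the bound
$\exp\big(O(n(\log n)^2\log q)\big)$ of Halasi, Mar\'oti, Pyber and
Qiao~\cite{HMPQ19}.

Our method is to run a random walk through an equivariant embedding.
Let $\pi$ be an orthogonal representation of $G$ on a real Hilbert
space $\calH$, and let $f:G\to\calH$ be a $1$-cocycle for $\pi$, that
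is, $f(xy)=f(x)+\pi(x)f(y)$. Naor and Peres~\cite{NP08} showed that
the image of the random walk under $f$ is at most diffusive, and used
this to bound compression exponents in terms of the speed of the walk.
Theirs is an estimate on the trace of a covariance operator. We
estimate a determinant instead, which limits the number of directions
in which the image of the walk can spread. The outcome is that on a
group of slow growth every nearly harmonic cocycle is nearly finite
dimensional.

\begin{thm}\label{thm:projection}
There is a universal constant $R_0$ with the following property.
Assume that
\begin{equation}\label{eq:group assumption}
R\ge R_0,\qquad 1\le d\le \log R,\qquad |B_S(R)|\le R^d,\qquad |S|\le(\log R)^3.
\end{equation}
Let $f$ be a $1$-cocycle for an orthogonal representation $\pi$ of $G$
on $\calH$, such that
\begin{equation}\label{eq:cocycle assumption}
\max_{s\in S}\|f(s)\|\le 1\qquad\text{and}\qquad
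\Big\|\frac1{|S|}\sum_{s\in S}f(s)\Big\|\le R^{-9/10}.
\end{equation}
Then there is an orthogonal projection $P$ on $\calH$, of rank at most
$20d$, such that for every $s\in S$,
\begin{equation}\label{eq:almost invariant}
\|(I-P)\pi(s)P\|\le R^{-1/10}\qquad\text{and}\qquad \|(I-P)f(s)\|\le R^{-1/10}.
\end{equation}
\end{thm}

What matters here is that the rank is linear in $d$, while the error
is a power of $R$ that does not depend on $d$.

Several ideas below come from earlier work. The plan of producing a
nearly finite dimensional space of harmonic functions, finding elements
that act on it with small rotation, and then taking commutators as in
the theorems of Jordan and Bieberbach, is that of Shalom and
Tao~\cite{ST10}, following Kleiner~\cite{Kle10}. Lee and
Makarychev~\cite{LM08} adapted Kleiner's argument to finite groups.
Choosing a scale at which a determinant grows slowly goes back to
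Colding and Minicozzi~\cite{CM97}. The covariance of a harmonic cocycle
along the random walk is central to Ozawa's proof of Gromov's
theorem~\cite{Oza18} (see also~\cite{EO18}), and we build our cocycles
by smoothing almost invariant vectors, as Lee and Peres do
in~\cite{LP13}. There are two new ingredients. The first is the proof
of the dimension bound (Section~\ref{sec:covariance}), in which
Kleiner's Poincar\'e inequality is replaced by a maximum principle for
a Gaussian process. The second is the induction
(Section~\ref{sec:commutators}). Passing to commutators keeps the
volume bound essentially fixed and {\em raises} the radius from $R$ to
$R^{13/12}$, so that losses do not accumulate. When there are no short
elements of small rotation, we get a much smaller volume bound at a
smaller radius instead.

Section~\ref{sec:counting} contains preliminary lemmas.
Theorem~\ref{thm:main} is proved in Section~\ref{sec:nilpotent}, and
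Corollary~\ref{cor:walk} and Theorem~\ref{thm:simple} are proved in
Section~\ref{sec:applications}. Some open problems are listed in
Section~\ref{sec:open}.

\section{Short generators and almost invariant vectors}\label{sec:counting}

The notation $a\lesssim b$ means that $a\le Cb$ for a universal
constant $C$. Logarithms are natural unless a base is indicated. We
write $x^y\coloneqq y^{-1}xy$ and $[x,y]\coloneqq x^{-1}y^{-1}xy$. Let
$$
\mu\coloneqq\frac12\delta_e+\frac1{2|S|}\sum_{s\in S}\delta_s,
$$
let $\{\sigma_k\}_{k=1}^\infty$ be independent with law $\mu$, and let
$W_t\coloneqq\sigma_1\cdots\sigma_t$ be the lazy random walk, with
$W_0=e$. Its Markov operator is $Qu(x)\coloneqq\sum_s\mu(s)u(xs)$.
Denote by $\pi_0$ the right regular representation on the real space
$\ell_2(G)$, so that $(\pi_0(g)u)(x)=u(xg)$. On $\ell_2(G)$ we have
$0\le Q\le I$, and
\begin{equation}\label{eq:energy}
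\sum_s\mu(s)\|\pi_0(s)u-u\|_2^2=2\langle u-Qu,u\rangle.
\end{equation}

The three lemmas of this section are quantitative forms of standard
facts. The first is Milnor's counting argument~\cite{Mil68}.

\begin{lem}\label{lem:milnor}
Assume that $|B_S(R)|\le e^v$, where $v\ge1$, and put
$q\coloneqq\lceil 2v\rceil$, so that $2^q>e^v$ and $q\le 3v$.
\begin{enumerate}
\item[{\rm (i)}] If $X\subseteq B_S(R/q)$ then $\langle X\rangle$ is
generated by fewer than $q$ elements of $X$.
\item[{\rm (ii)}] If $X\subseteq B_S(L)$ and $q(L+2q)\le R$, then the
normal closure of $X$ in $G$ is generated by
$\{x^y:\ x\in X,\ y\in B_S(q)\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $x_1,\ldots,x_q\in B_S(R/q)$ satisfy
$x_i\notin\langle x_1,\ldots,x_{i-1}\rangle$ for all $i$. The products
$x_1^{\e_1}\cdots x_q^{\e_q}$, $\e\in\{0,1\}^q$, are then distinct, as
one sees by looking at the last coordinate in which two exponent
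vectors differ. They all lie in $B_S(R)$, which is impossible since
$2^q>e^v$. Thus there is no such sequence, and (i) follows.

For (ii), let $N_j$ be generated by
$\{x^y:\ x\in X,\ y\in B_S(j)\}$. By the previous paragraph the
inclusions $N_0\subseteq N_1\subseteq\cdots\subseteq N_q$ cannot all be
strict. If $N_j=N_{j+1}$ then $N_j$ is normalized by $S$, so it is the
normal closure of $X$.
\end{proof}

The second lemma is a version of the inequality of Coulhon and
Saloff-Coste~\cite{CSC93}.

\begin{lem}\label{lem:ball}
Let $\xi:G\to[0,\infty)$ be finitely supported with $\|\xi\|_2=1$. Let
$T\subseteq G$ be a finite symmetric set such that
$\|\pi_0(g)\xi-\xi\|_2\le 1/L$ for all $g\in T$. Then the ball of
radius $L$ in the group $\langle T\rangle$ satisfies
$|B_T(L)|\le 2\|\xi\|_1^2$.
\end{lem}

\begin{proof}
If $g\in B_T(L)$ then $\|\pi_0(g)\xi-\xi\|_2\le1$, and so
$\langle\pi_0(g)\xi,\xi\rangle\ge\frac12$. These inner products are
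nonnegative for all $g\in G$, and their sum over $G$ is $\|\xi\|_1^2$.
\end{proof}

The third lemma goes in the opposite direction.

\begin{lem}\label{lem:barrier}
Assume that $|B_S(R)|\le e^v$, where $v\ge 1$ and $R\ge 24v$. Then there
are finitely supported functions $\varphi,\xi:G\to[0,\infty)$ such that
$\varphi$ vanishes outside $B_S(R/2)$,
\begin{equation}\label{eq:phi}
\max_G\varphi=1,\qquad \varphi-Q\varphi\le (12v/R)^2\quad\text{on } G,
\end{equation}
and
\begin{equation}\label{eq:xi}
\|\xi\|_2=1,\qquad \|\xi\|_1^2\le 16e^v,\qquad \|\xi-Q\xi\|_2\le 4(12v/R)^2.
\end{equation}
\end{lem}

\begin{proof}
Put $q\coloneqq\lceil2v\rceil$ and $m\coloneqq\lfloor R/(2q)\rfloor$,
so that $m\ge R/(12v)\ge2$. Since $2^q>e^v$, there is
$j\in\{0,\ldots,q-1\}$ with $|B_S((j+1)m)|\le 2|B_S(jm)|$. Let $u(x)$
equal $1$ when $|x|\le jm$, vanish when $|x|\ge (j+1)m$, and be affine
in $|x|$ in between. By~\eqref{eq:energy},
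$$
\langle u-Qu,u\rangle\le\frac{|B_S((j+1)m)|}{2m^2}\le\frac{\|u\|_2^2}{m^2}.
$$
Hence the principal submatrix of $Q$ indexed by $B_S(R/2)$ has largest
eigenvalue at least $1-m^{-2}$. Let $\varphi$ be a corresponding
nonnegative eigenvector with maximum $1$, extended by zero. Then
$Q\varphi\ge(1-m^{-2})\varphi$ on all of $G$, which
gives~\eqref{eq:phi}.

It also follows that
$\|Q^{m^2}\varphi\|_2\ge(1-m^{-2})^{m^2}\|\varphi\|_2\ge\frac14\|\varphi\|_2$.
Set $\xi\coloneqq Q^{m^2}\varphi/\|Q^{m^2}\varphi\|_2$. We have
$\|Q^{m^2}\varphi\|_1=\|\varphi\|_1\le e^{v/2}\|\varphi\|_2$, and
$\|(I-Q)Q^{m^2}\|\le m^{-2}$ because $0\le Q\le I$. This
proves~\eqref{eq:xi}.
\end{proof}

\section{The covariance of a cocycle along the random walk}\label{sec:covariance}

In this section we assume~\eqref{eq:group assumption}
and~\eqref{eq:cocycle assumption}, and we write
$$
v\coloneqq d\log R\qquad\text{and}\qquad \tau\coloneqq\lfloor R^{1/4}\rfloor.
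$$
Thus $\log R\le v\le(\log R)^2$. The constant $R_0$ is taken large
enough for the fixed powers of $\log R$ that occur below to be absorbed
by the fixed positive powers of $R$.

For $w\in\calH$ let $w\otimes w$ be the operator
$z\mapsto\langle z,w\rangle w$. The increments of $f$ along the walk
are $\Delta_i\coloneqq f(W_{i+1})-f(W_i)=\pi(W_i)f(\sigma_{i+1})$.
Define
$$
\Sigma_t\coloneqq\sum_{i=0}^{t-1}\E\left[\Delta_i\otimes\Delta_i\right].
$$
These are positive semidefinite operators of finite rank, with
$0=\Sigma_0\le\Sigma_1\le\cdots$. Conditioning on $\sigma_1$ gives
\begin{equation}\label{eq:recursion}
\Sigma_{t+1}=\Sigma_1+\sum_s\mu(s)\pi(s)\Sigma_t\pi(s)^*.
\end{equation}
When $\sum_{s\in S}f(s)=0$ the process $f(W_t)$ is a martingale and
$\Sigma_t$ is its covariance. All the determinants below are of finite
rank perturbations of the identity, and all the traces are of finite
rank operators.

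Theorem~\ref{thm:projection} is a consequence of the following
inequality.

\begin{thm}\label{thm:det}
Under the assumptions~\eqref{eq:group assumption}
and~\eqref{eq:cocycle assumption},
\begin{equation}\label{eq:det}
\log\det\left(I+R^{1/4}\Sigma_\tau\right)\le 5v.
\end{equation}
In particular, at most $20d$ eigenvalues of $\Sigma_\tau$, counted with
multiplicity, are greater than or equal to $1$.
\end{thm}

We first derive Theorem~\ref{thm:projection}, and then return to
Theorem~\ref{thm:det}.

\begin{proof}[Proof of Theorem~\ref{thm:projection}]
Put $M_t\coloneqq I+\Sigma_t$. We have $\log\det M_0=0$, and
$\log\det M_\tau\le5v$ by~\eqref{eq:det}. So there is
$t\in\{0,\ldots,\tau-1\}$ for which
$$
\delta\coloneqq\log\det M_{t+1}-\log\det M_t\le\frac{5v}{\tau}.
$$
Write $J\coloneqq M_{t+1}^{-1}$, so that $0\le J\le I$. For
$s\in S\cup\{e\}$ consider the positive definite operator
$$
K_s\coloneqq J^{1/2}\pi(s)M_t\pi(s)^*J^{1/2}.
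$$
Then $\tr\log K_s=\log\det K_s=-\delta$. By~\eqref{eq:recursion} we
have $\sum_s\mu(s)(K_s-I)=-J^{1/2}\Sigma_1J^{1/2}$. Taking the trace,
we obtain the identity
\begin{equation}\label{eq:identity}
\sum_s\mu(s)\Big(\tr\left(K_s-I-\log K_s\right)+\langle Jf(s),f(s)\rangle\Big)=\delta.
\end{equation}
Since $x-1-\log x\ge0$ for $x>0$, all the terms in~\eqref{eq:identity}
are nonnegative. Moreover $\mu(s)\ge1/(2|S|)$, and
$2|S|\delta\le\omega^2$, where $\omega\coloneqq R^{-1/9}$. Hence for
every $s\in S\cup\{e\}$,
\begin{equation}\label{eq:J f}
\langle Jf(s),f(s)\rangle\le\omega^2,
\end{equation}
and every eigenvalue $x$ of $K_s$ satisfies $x-1-\log x\le\omega^2$. As
$\omega$ is small, the latter implies $|x^{-1}-1|\le2\omega$. Therefore
$$
\left\|\pi(s)M_t^{-1}\pi(s)^*-J\right\|=\left\|J^{1/2}\left(K_s^{-1}-I\right)J^{1/2}\right\|\le2\omega.
$$
The case $s=e$ says that $\|M_t^{-1}-J\|\le2\omega$, and we conclude
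that
\begin{equation}\label{eq:J commutes}
s\in S\implies\|J\pi(s)-\pi(s)J\|\le4\omega.
\end{equation}

Because $\Sigma_{t+1}\le\Sigma_\tau$, Theorem~\ref{thm:det} shows that
the spectrum of $J$ in $[0,\frac12]$ consists of at most $20d$
eigenvalues, counted with multiplicity. Hence it misses an interval
$(a,a')\subseteq[\frac14,\frac12]$ with $a'-a\ge1/(4(20d+1))$. Let $P$
be the spectral projection of $J$ corresponding to $[0,a]$. Its rank is
at most $20d$. Since $I-P\le4J$, \eqref{eq:J f} gives
$\|(I-P)f(s)\|\le2\omega\le R^{-1/10}$.

Finally, fix $s\in S$ and let $Y\coloneqq(I-P)\pi(s)P$. Then
$\|JY\|\ge a'\|Y\|$ and $\|YJ\|\le a\|Y\|$, while
$JY-YJ=(I-P)(J\pi(s)-\pi(s)J)P$. By~\eqref{eq:J commutes},
$$
\|Y\|\le\frac{4\omega}{a'-a}\le16(20d+1)R^{-1/9}\le R^{-1/10},
$$
which completes the proof of~\eqref{eq:almost invariant}.
\end{proof}

The idea behind Theorem~\ref{thm:det} is that a nearly harmonic
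function is nearly constant around a point where it is maximal. We add
a barrier to a random coordinate of $f$ so as to keep its maximum well
inside $B_S(R)$. There are at most $e^v$ possible locations for the
maximum, and this yields a lower bound on a Gaussian small ball
probability. Contact points are used in a similar way in the
Alexandrov--Bakelman--Pucci maximum principle; see~\cite{KT90} for a
discrete version of it.

\begin{proof}[Proof of Theorem~\ref{thm:det}]
Let $\{Z(x)\}_{x\in G}$ be a centered Gaussian process with
$\E[Z(x)Z(y)]=\langle f(x),f(y)\rangle$, independent of the walk. We
write $\E_W$ for expectation with respect to the walk alone. Since
$f(xs)-f(x)=\pi(x)f(s)$, \eqref{eq:cocycle assumption} shows that for
$x\in B_S(R)$ and $s\in S$ the variables $Z(x)$, $Z(xs)-Z(x)$ and
$Z(x)-QZ(x)$ have standard deviations at most $R$, $1$ and $R^{-9/10}$,
respectively. Let $\Omega$ be the event that for all such $x$ and $s$,
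\begin{equation}\label{eq:good event}
|Z(x)|\le vR,\qquad |Z(xs)-Z(x)|\le v,\qquad |Z(x)-QZ(x)|\le vR^{-9/10}.
\end{equation}
By the union bound,
$\Pr[\Omega]\ge1-2(|S|+2)e^{v}e^{-v^2/2}\ge\frac12$.

Take $\varphi$ from Lemma~\ref{lem:barrier} and define
$$
U\coloneqq Z+3vR\varphi.
$$
On $\Omega$ we have $U\ge2vR$ at a point where $\varphi=1$, and
$U\le vR$ on $B_S(R)\setminus B_S(R/2)$. So on $\Omega$ the maximum of
$U$ over $B_S(R)$ is attained in $B_S(R/2)$. Consequently there is a
deterministic point $x_0\in B_S(R/2)$ such that the event
$$
\Omega_0\coloneqq\Omega\cap\Big\{U(x_0)=\max_{B_S(R)}U\Big\}
$$
has probability at least $\frac12e^{-v}$.

Assume that $\Omega_0$ occurs. By~\eqref{eq:phi}
and~\eqref{eq:good event}, everywhere on $B_S(R)$ we have
$$
U-QU\le vR^{-9/10}+\frac{432v^3}{R}\le R^{-4/5}.
$$
For $0\le i\le\tau$ the point $x_0W_i$ lies in $B_S(R)$, so that
$U(x_0W_i)\le U(x_0)$. Hence
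\begin{equation}\label{eq:flat}
\E_W\big[|U(x_0)-U(x_0W_i)|\big]=U(x_0)-Q^iU(x_0)
=\sum_{j=0}^{i-1}\E_W\big[(U-QU)(x_0W_j)\big]\le\tau R^{-4/5}.
\end{equation}

We remove the barrier by symmetrization. Let $Z'$ be an independent
copy of $Z$, put $U'\coloneqq Z'+3vR\varphi$, and set
$F\coloneqq Z-Z'=U-U'$. Define
$$
\Theta\coloneqq\sum_{i=0}^{\tau-1}\E_W\left[\big(F(x_0W_{i+1})-F(x_0W_i)\big)^2\right].
$$
With probability at least $\frac14e^{-2v}$ the event $\Omega_0$ occurs
for both $Z$ and $Z'$. In that case, for $i<\tau$, the quantity
$|F(x_0W_{i+1})-F(x_0W_i)|$ is at most $2v$ by~\eqref{eq:good event},
and its $\E_W$-expectation is at most $4\tau R^{-4/5}$
by~\eqref{eq:flat}. So $\Theta\le8v\tau^2R^{-4/5}\le R^{-1/4}$, and we
have shown that
\begin{equation}\label{eq:small ball}
\Pr\left[\Theta\le R^{-1/4}\right]\ge\frac14e^{-2v}.
\end{equation}

It remains to identify the law of $\Theta$. With the weights
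$w(y,s)\coloneqq\mu(s)\sum_{i<\tau}\Pr[W_i=y]$, the variable $\Theta$
is the squared Euclidean norm of the centered Gaussian vector with
coordinates $\sqrt{w(y,s)}\,\big(F(x_0ys)-F(x_0y)\big)$. Since
$\pi(x_0)$ is orthogonal, the covariance matrix of this vector is twice
the Gram matrix of the vectors $\sqrt{w(y,s)}\,\pi(y)f(s)$. The nonzero
eigenvalues $\{\lambda_j\}$ of this Gram matrix are those of
$\Sigma_\tau$. Thus $\Theta$ has the law of
$2\sum_j\lambda_j\gamma_j^2$, where the $\gamma_j$ are independent
standard Gaussians. Using~\eqref{eq:small ball},
$$
\det\left(I+R^{1/4}\Sigma_\tau\right)^{-1/2}=\prod_j\left(1+R^{1/4}\lambda_j\right)^{-1/2}
=\E\left[e^{-R^{1/4}\Theta/4}\right]\ge\frac14e^{-2v-1/4}.
$$
As $v$ is large, this gives~\eqref{eq:det}. Each eigenvalue
$\lambda_j\ge1$ contributes at least $\frac14\log R$ to the left hand
side of~\eqref{eq:det}, which proves the last assertion.
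\end{proof}

\section{The behavior of the cocycle under commutators}\label{sec:commutators}

From now on $\eta>0$ is a universal constant, small enough for the
finitely many numerical inequalities below to hold. Call a pair
$(v,\ell)$ of positive numbers {\em admissible} for $(G,S)$ if
$$
\big|B_S\big(e^\ell\big)\big|\le e^v\qquad\text{and}\qquad v\le\eta^2\ell^2.
$$
We measure the complexity of such a pair by
$$
\Psi(v,\ell)\coloneqq\frac{v^{3/4}}{\eta\,\ell^{1/2}}.
$$
Every admissible pair satisfies
\begin{equation}\label{eq:Psi upper}
\Psi(v,\ell)\le\sqrt\eta\,\ell,
\end{equation}
and
\begin{equation}\label{eq:Psi lower}
v\ge\ell\implies \ell\ge\eta^{-2}\quad\text{and}\quad\Psi(v,\ell)\ge v^{1/4}/\eta.
\end{equation}
If on the other hand $v<\ell$, then the ball of radius $R=e^\ell$ has
fewer than $R$ elements. In that case some sphere of radius at most $R$
is empty, so $G=B_S(R)$ is finite.

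Recall that a subgroup $A$ of $G$ is {\em subnormal} if there is a
finite chain of subgroups from $A$ to $G$, each normal in the next. The
aim of this section is the following theorem.

\begin{thm}\label{thm:subnormal}
Assume that $G$ is nontrivial and that $(v,\ell)$ is admissible for
$(G,S)$, and write $\Psi=\Psi(v,\ell)$. Then $G$ has a subnormal
subgroup $A$ such that
\begin{enumerate}
\item[{\rm (i)}] $A$ contains an element $g\neq e$ with $|g|_S\le e^{100\Psi}$;
\item[{\rm (ii)}] either $A$ is Abelian, or $A$ is finite and $|A|\le e^{v+\Psi}$.
\end{enumerate}
\end{thm}

The inductive step in its proof is the next proposition.

\begin{prop}\label{prop:step}
In the setting of Theorem~\ref{thm:subnormal}, assume that $v\ge\ell$.
Then there is a symmetric set $T\subseteq B_S(e^{2\Psi})$ which
generates a nontrivial normal subgroup $H$ of $G$, such that either $H$
is Abelian, or $(H,T)$ has an admissible pair $(v',\ell')$ with
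\begin{equation}\label{eq:progress}
v'\le v+4\qquad\text{and}\qquad\Psi(v',\ell')\le0.97\,\Psi.
\end{equation}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:subnormal}]
We use induction on $\lfloor\Psi\rfloor$, simultaneously for all
$(G,S)$. If $v<\ell$ then $|G|\le e^v$, and we take $A=G$ and any
$g\in S\setminus\{e\}$. Otherwise $\Psi\ge1/\eta$
by~\eqref{eq:Psi lower}, and we apply Proposition~\ref{prop:step}. If
$H$ is Abelian we take $A=H$ and $g\in T\setminus\{e\}$. If it is not,
then $\Psi'\coloneqq\Psi(v',\ell')\le0.97\Psi\le\Psi-4$, and the
inductive hypothesis for $(H,T)$ provides $A$ and $g$. The subgroup $A$
is subnormal in $G$, and
$$
|g|_S\le e^{2\Psi}|g|_T\le e^{2\Psi+100\Psi'}\le e^{100\Psi}.
$$
Assertion (ii) holds because $v'+\Psi'\le v+\Psi$.
\end{proof}

For the proof of Proposition~\ref{prop:step} we need approximate
versions of the classical estimates for the commutator of two Euclidean
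isometries.

\begin{lem}\label{lem:commutator}
Let $f$ be a $1$-cocycle for an orthogonal representation $\pi$, and
let $P$ be an orthogonal projection. Assume that $\|f(s)\|\le1$,
$\|(I-P)\pi(s)P\|\le\theta$ and $\|(I-P)f(s)\|\le\theta$ for all
$s\in S$. Define the rotation of $g\in G$ to be
$\rho(g)\coloneqq\|(\pi(g)-I)P\|$. Then for all $g,h\in G$,
\begin{align}
\|(I-P)\pi(g)P\|&\le\theta|g|,\label{eq:leak}\\
\rho\big(g^h\big)&\le\rho(g)+2\theta|h|,\label{eq:conjugate}\\
\rho([g,h])&\le2\rho(g)\rho(h)+2\theta(|g|+|h|),\label{eq:rotation}\\
\|f([g,h])\|&\le\rho(g)|h|+\rho(h)|g|+2\theta\left(|g|^2+|h|^2\right).\label{eq:translation}
\end{align}
\end{lem}

\begin{proof}
Inserting $I=P+(I-P)$ between $\pi(g)$ and $\pi(h)$ shows that
$g\mapsto\|(I-P)\pi(g)P\|$ is subadditive, which
gives~\eqref{eq:leak}. In the same way
$\|(I-P)\pi(g)f(s)\|\le\theta(|g|+1)$ for $s\in S$. Summing along a
geodesic, we get
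\begin{equation}\label{eq:leak f}
\|f(g)\|\le|g|\qquad\text{and}\qquad\|(I-P)f(g)\|\le\theta|g|^2.
\end{equation}
Next, every $w\in\calH$ satisfies
\begin{equation}\label{eq:basic}
\|(\pi(g)-I)w\|\le\rho(g)\|w\|+2\|(I-P)w\|.
\end{equation}
Since $\rho(g^h)=\|(\pi(g)-I)\pi(h)P\|$, the
bound~\eqref{eq:conjugate} follows from~\eqref{eq:basic}
and~\eqref{eq:leak}. Since $[g,h]=(hg)^{-1}gh$, we have
\begin{align*}
\rho([g,h])&=\big\|(\pi(g)-I)(\pi(h)-I)P-(\pi(h)-I)(\pi(g)-I)P\big\|,\\
\|f([g,h])\|&=\|f(gh)-f(hg)\|=\big\|(\pi(g)-I)f(h)-(\pi(h)-I)f(g)\big\|.
\end{align*}
Apply~\eqref{eq:basic} to each of the four terms. Together
with~\eqref{eq:leak} this gives~\eqref{eq:rotation}, and together
with~\eqref{eq:leak f} it gives~\eqref{eq:translation}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Write
$$
R\coloneqq e^\ell,\qquad d\coloneqq v/\ell,\qquad r\coloneqq e^\Psi,\qquad
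q\coloneqq\lceil2v\rceil,\qquad\theta\coloneqq R^{-1/10}.
$$
By admissibility, \eqref{eq:Psi upper} and~\eqref{eq:Psi lower},
\begin{equation}\label{eq:sizes}
\eta^{-2}\le\ell\le v\le\eta^2\ell^2\qquad\text{and}\qquad v^{10}\le r\le R^{\sqrt\eta}.
\end{equation}
Replacing $S$ by a symmetric generating subset only shrinks the balls,
so by Lemma~\ref{lem:milnor}(i) we may assume that $|S|\le2q\le6v$.
Then~\eqref{eq:group assumption} holds.

Take $\xi$ from Lemma~\ref{lem:barrier}, and consider the following
$1$-cocycle for $\pi_0$:
\begin{equation}\label{eq:def f}
f(g)\coloneqq\frac{R}{v^2}\big(\pi_0(g)\xi-\xi\big).
\end{equation}
By~\eqref{eq:energy} and~\eqref{eq:xi}, for $s\in S$ we have
$\|\pi_0(s)\xi-\xi\|_2^2\le4|S|\,\|\xi-Q\xi\|_2\lesssim v^3/R^2$, so
that $\|f(s)\|_2^2\lesssim1/v$. Also,
$$
\Big\|\frac1{|S|}\sum_{s\in S}f(s)\Big\|_2=\frac{2R}{v^2}\|Q\xi-\xi\|_2\lesssim\frac1R.
$$
Hence~\eqref{eq:cocycle assumption} holds. Let $P$ be the projection
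given by Theorem~\ref{thm:projection}, and let $\rho$ be as in
Lemma~\ref{lem:commutator}. We distinguish between two cases.

\medskip
\noindent{\bf Case 1: $|B_S(r)|\le e^{1500d^2}$.} Take $H=G$, $T=S$,
$v'=1500d^2$ and $\ell'=\Psi$. Since $\sqrt v\le\eta\ell$,
$$
v'=\frac{1500\sqrt v}{\ell}\cdot\frac{v^{3/2}}{\ell}\le1500\eta\cdot\eta^2\Psi^2\le\eta^2(\ell')^2.
$$
So $(v',\ell')$ is admissible. Moreover $v'\le1500\eta^2v\le v$, and
$\Psi(v',\ell')\le\sqrt\eta\,\Psi$ by~\eqref{eq:Psi upper}. This
proves~\eqref{eq:progress}.

\medskip
\noindent{\bf Case 2: $|B_S(r)|>e^{1500d^2}$.} The operators
$P\pi_0(x)P$ lie in the unit ball of a real normed space of dimension
at most $400d^2$. By comparison of volumes, a subset of this ball whose
points are at mutual distances greater than $\frac1{20}$ has
cardinality at most
\begin{equation}\label{eq:packing}
41^{400d^2}\le e^{1500d^2}.
\end{equation}
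Hence there are distinct $x_1,x_2\in B_S(r)$ with
$\|P(\pi_0(x_1)-\pi_0(x_2))P\|\le\frac1{20}$. By~\eqref{eq:leak} the
element $g\coloneqq x_2^{-1}x_1$ satisfies
\begin{equation}\label{eq:small rotation}
g\neq e,\qquad|g|\le2r,\qquad\rho(g)=\|(\pi_0(x_1)-\pi_0(x_2))P\|\le\frac1{20}+2\theta r.
\end{equation}

Let $N$ be the normal closure of $g$ in $G$, and let
$N=N^{(0)}\supseteq N^{(1)}\supseteq\cdots$ be its derived series, all
of whose terms are normal in $G$. Put
$k\coloneqq\lceil\log_2\ell\rceil+1$, and define symmetric sets
$T_0,\ldots,T_k$ by
$$
T_0\coloneqq\left\{\big(g^{\pm1}\big)^y:\ y\in B_S(q)\right\},\qquad
T_{j+1}\coloneqq\big\{[a,b]^y:\ a,b\in T_j,\ y\in B_S(q)\big\}.
$$
The numbers $L_j\coloneqq4^j(2r+3q)-q$ satisfy $L_0=2r+2q$ and
$L_{j+1}=4L_j+3q$, so $T_j\subseteq B_S(L_j)$. By~\eqref{eq:sizes},
$$
L_k\le16\ell^2(2r+3q)\le r^2\le R/q.
$$
Now $N^{(j+1)}$ is the normal closure in $G$ of the commutators of any
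generating set of $N^{(j)}$. So Lemma~\ref{lem:milnor}(ii) shows, by
induction on $j$, that $T_j$ generates $N^{(j)}$ for $0\le j\le k$. If
$N^{(k)}$ is trivial then the last nontrivial term $N^{(j)}$ is
Abelian, and we take $H=N^{(j)}$ and $T=T_j$. We may therefore assume
that $N^{(k)}$ is nontrivial, and we take $H=N^{(k)}$ and $T=T_k$.

Let $\rho_j\coloneqq\max_{a\in T_j}\rho(a)$.
By~\eqref{eq:small rotation}, \eqref{eq:conjugate}
and~\eqref{eq:sizes} we have $4\rho_0\le\frac13$.
By~\eqref{eq:rotation} and~\eqref{eq:conjugate}, for $j<k$,
$$
\rho_{j+1}\le2\rho_j^2+4\theta L_j+2\theta q\le2\rho_j^2+\theta r^2,
$$
and hence $4\rho_{j+1}\le\max\{(4\rho_j)^2,8\theta r^2\}$. Since
$8\theta r^2\le1$, it follows by induction that
$$
4\rho_j\le\max\left\{3^{-2^j},8\theta r^2\right\}.
$$
As $2^{k-1}\ge\ell$, we conclude that $\rho_{k-1}\le2\theta r^2$.

Every $h\in T_k$ has the form $[a^y,b^y]$ with $a,b\in T_{k-1}$ and
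$y\in B_S(q)$. The elements $a^y$ and $b^y$ have length at most $r^2$,
and by~\eqref{eq:conjugate} their rotations are at most $3\theta r^2$.
Thus $\|f(h)\|_2\le10\,\theta r^4$ by~\eqref{eq:translation}. In view
of~\eqref{eq:def f} and~\eqref{eq:sizes}, this means that
$$
h\in T\implies\|\pi_0(h)\xi-\xi\|_2\le\frac{10v^2r^4}{R^{11/10}}\le R^{-13/12}.
$$
Lemma~\ref{lem:ball} and~\eqref{eq:xi} now give
$$
\big|B_T\big(R^{13/12}\big)\big|\le32e^v\le e^{v+4}.
$$
Set $v'=v+4$ and $\ell'=\frac{13}{12}\ell$. Since $v$ is large,
$v'\le\left(\frac{13}{12}\right)^2v\le\eta^2(\ell')^2$, so
$(v',\ell')$ is admissible for $(H,T)$. Finally,
$$
\Psi(v',\ell')=\left(1+\frac4v\right)^{3/4}\left(\frac{12}{13}\right)^{1/2}\Psi\le0.97\,\Psi,
$$
which proves~\eqref{eq:progress}.
\end{proof}

\section{From subnormal subgroups to virtual nilpotence}\label{sec:nilpotent}

We will use four classical facts. The first three can be found
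in~\cite{Rob96}, in Sections 12.1, 5.2 and 15.1, respectively.

\begin{enumerate}
\item[(A)] (Hirsch, Plotkin.) Every group has a largest normal locally
nilpotent subgroup. Every group also has a largest normal locally
finite subgroup, since local finiteness is preserved by extensions.
\item[(B)] (P. Hall.) If $N$ is a normal subgroup of $\Gamma$, and both
$N$ and $\Gamma/[N,N]$ are nilpotent, then $\Gamma$ is nilpotent.
\item[(C)] (Lie, Kolchin, Mal'cev.) A solvable subgroup of
$\mathrm{GL}_m(\C)$ has a subgroup of finite index which is conjugate
to a group of upper triangular matrices.
\item[(D)] (A weak form of a theorem of Blanksby and
Montgomery~\cite{BM71}.) There is a universal $c_0>0$ such that a
nonzero algebraic integer of degree at most $m$ is either a root of
unity or has a Galois conjugate of modulus at least $1+c_0m^{-3}$.
\end{enumerate}

The following lemma lets us test unipotence on short elements.

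\begin{lem}\label{lem:unipotent}
Let $\alpha:G\to\mathrm{GL}_m(\C)$ be a homomorphism with virtually
solvable image. Assume that for every $h\in B_S(2m)$ all the
eigenvalues of $\alpha(h)$ are roots of unity. Then some subgroup of
finite index in $G$ acts trivially on every composition factor of the
$G$-module $\C^m$.
\end{lem}

\begin{proof}
By (C) there is a normal subgroup $G_0$ of finite index in $G$ such
that $\alpha(G_0)$ is triangularizable. Let $E$ be a composition
factor. For a homomorphism $\chi:G_0\to\C^\times$ let $E_\chi$ be the
subspace of $E$ on which $G_0$ acts by the scalars $\chi$. Some
$E_\chi$ is nonzero, and $G$ permutes these subspaces. By
irreducibility $E$ is their direct sum, and at most $m$ of them are
nonzero.

Fix $\chi$ with $E_\chi\neq0$. The stabilizer $G_\chi$ of $E_\chi$
contains $G_0$ and has index at most $m$ in $G$. By Schreier's lemma it
is generated by $G_\chi\cap B_S(2m)$. The homomorphism
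$h\mapsto\det(h|_{E_\chi})$ sends each of these finitely many
generators to a root of unity, so it has finite image. On $G_0$ it
equals $\chi^{\dim E_\chi}$, and therefore $\chi$ has finite image. The
intersection of the kernels of the finitely many $\chi$ that occur is
the required subgroup.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $c\coloneqq\eta^2$. We fix $R$ and use induction on $|B_S(R)|$,
simultaneously for all $(G,S)$ that satisfy~\eqref{eq:main}. Put
$\ell\coloneqq\log R$ and $v\coloneqq\log|B_S(R)|$. If $v<\ell$ then
$G$ is finite and there is nothing to prove. So assume that $v\ge\ell$.
Then $(v,\ell)$ is admissible and $\ell\ge\eta^{-2}$. Put
$q\coloneqq\lceil2v\rceil$, and note that $q\le(\log R)^2$.

By Theorem~\ref{thm:subnormal} and~\eqref{eq:Psi upper} there is
$g\neq e$ with $|g|\le\sqrt R$ which lies in a subnormal subgroup $A$
that is Abelian or finite. Let $N$ be the normal closure of $g$ in $G$.
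By the two parts of Lemma~\ref{lem:milnor}, $N$ is generated by fewer
than $q$ elements of $B_S(\sqrt R+2q)$.

The two subgroups described in (A) are characteristic. Ascending a
subnormal chain from $A$ to $G$, we see that $A$ is contained in a
normal subgroup of $G$ which is locally nilpotent or locally finite.
This normal subgroup contains the finitely generated group $N$. Hence
$N$ is nilpotent or finite.

The quotient map $G\to G/N$ identifies the elements $g$ and $e$ of
$B_S(R)$. So $G/N$ is virtually nilpotent by the inductive hypothesis.
Let $G_1\supseteq N$ be a subgroup of finite index in $G$ such that
$G_1/N$ is nilpotent. If $N$ is finite then its centralizer in $G_1$
has finite index and is a central extension of a nilpotent group, so we
are done.

Assume then that $N$ is nilpotent. The quotient of $N/[N,N]$ by its
finite torsion subgroup is isomorphic to $\Z^m$ for some $m<q$.
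Conjugation defines a homomorphism $\alpha:G\to\mathrm{GL}_m(\Z)$ which
factors through $G/N$. We claim that for $h\in B_S(2m)$ all the
eigenvalues of $\alpha(h)$ are roots of unity.

If not, then by (D) the matrix $\alpha(h)$ has an eigenvalue $\lambda$
such that $|\lambda|^n\ge2$ for some positive integer $n\lesssim q^3$.
A corresponding eigenvector of the transpose gives a nonzero
homomorphism $\phi:N\to(\C,+)$ with $\phi(hah^{-1})=\lambda\phi(a)$ for
all $a\in N$. Choose $a\in N\cap B_S(\sqrt R+2q)$ with $\phi(a)\neq0$.
For $\e=(\e_0,\ldots,\e_{q-1})\in\{0,1\}^q$ put
$$
a_\e\coloneqq\prod_{j=0}^{q-1}h^{nj}a^{\e_j}h^{-nj},\qquad\text{so that}\qquad
\phi(a_\e)=\phi(a)\sum_{j=0}^{q-1}\e_j\lambda^{nj}.
$$
Since $|\lambda^n|\ge2$, these $2^q$ values are distinct. But
$|a_\e|\le q\big(\sqrt R+2q+4nq^2\big)\le R$, which contradicts
$|B_S(R)|<2^q$. This proves the claim.

By Lemma~\ref{lem:unipotent} (which is not needed when $m=0$), the
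elements of $G_1$ that act trivially on all the composition factors of
$\C^m$, and also on the torsion subgroup of $N/[N,N]$, form a subgroup
$\Gamma$ of finite index in $G$. It contains $N$. Consider the lower
central series of $\Gamma/[N,N]$. One of its terms lies in $N/[N,N]$,
since $\Gamma/N$ is nilpotent. After $m$ further steps the series lies
in the torsion subgroup of $N/[N,N]$, and after one more step it is
trivial. So $\Gamma/[N,N]$ is nilpotent, and by (B) so is $\Gamma$.
\end{proof}

\begin{remark}
Theorem~\ref{thm:main} contains Gromov's theorem. The proof above uses
neither the solution of Hilbert's fifth problem nor the Tits
alternative, and it involves no passage to a limit.
\end{remark}

\section{Return probabilities and finite simple groups}\label{sec:applications}

\begin{proof}[Proof of Corollary~\ref{cor:walk}]
Put $n\coloneqq\lfloor t/2\rfloor$, and define $v$ by
$e^{-v}=\Pr[W_{2n}=e]=\|Q^n\delta_e\|_2^2$. Among the first $2n$ steps
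of the lazy walk, the number of steps that are drawn from $S$ is even
with probability $\frac12$. Since $\Pr[X_{2j}=e]$ is nonincreasing in
$j$,
\begin{equation}\label{eq:lazy}
\max_{x\in G}\Pr[X_t=x]\le\Pr[X_{2n}=e]\le2e^{-v}.
\end{equation}
So it is enough to prove that $v\gtrsim(\log t)^2$, and we may assume
that $v\le(\log t)^2$.

The unit vector $\xi\coloneqq e^{v/2}Q^n\delta_e$ satisfies
$\|\xi\|_1^2=e^v$. Jensen's inequality for the spectral measure of $Q$
at $\delta_e$ gives
$$
\langle Q\xi,\xi\rangle=\frac{\langle Q^{2n+1}\delta_e,\delta_e\rangle}{\langle Q^{2n}\delta_e,\delta_e\rangle}
\ge e^{-v/(2n)}\ge1-\frac v{2n}.
$$
By~\eqref{eq:energy}, for $s\in S$ we have
$\|\pi_0(s)\xi-\xi\|_2^2\le2|S|v/n\le t^{-2/5}$, provided that
$t\ge C|S|^2$ with $C$ large. Lemma~\ref{lem:ball} and
Theorem~\ref{thm:main} now yield
$$
2e^v\ge\big|B_S\big(t^{1/5}\big)\big|>\exp\left(\frac{\eta^2}{25}(\log t)^2\right),
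$$
as required. The entropy of $X_t$ is at least
$-\log\max_x\Pr[X_t=x]$, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
Take $c\coloneqq\eta^2$ and assume that $|B_S(R)|\le R^{c\log R}$. Then
$v\coloneqq\log|B_S(R)|$ and $\ell\coloneqq\log R$ form an admissible
pair, and $R$ is large because $\eta^2\ell^2\ge v\ge\log2$. The only
nontrivial subnormal subgroup of $G$ is $G$ itself, which is not
Abelian. So Theorem~\ref{thm:subnormal} and~\eqref{eq:Psi upper} give
$$
|G|\le R^{\sqrt\eta}\,|B_S(R)|.
$$
Points spaced $2\lfloor R\rfloor+1$ apart along a geodesic of length
$\diam_S(G)$ are the centers of disjoint balls of radius $R$. Hence
$\diam_S(G)\le3R^{1+\sqrt\eta}\le R^2$. To obtain~\eqref{eq:diam},
choose $R$ so that $R^{c\log R}=|G|$.
\end{proof}

\section{Discussion and further questions}\label{sec:open}

The exponent $\log R$ in Theorem~\ref{thm:main} is dictated by the
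packing bound~\eqref{eq:packing}. Case 1 of
Proposition~\ref{prop:step} makes progress only if $e^{1500d^2}$ is
smaller than the volume bound $R^d$ with which we started. The
bound~\eqref{eq:packing} ignores the fact that the operators
$P\pi_0(x)P$ nearly multiply like the elements of a group. For genuine
groups much more is true. Collins~\cite{Col07} showed, using the
classification of finite simple groups, that for $D\ge71$ every finite
subgroup of $\mathrm{GL}_D(\C)$ has an Abelian normal subgroup of index
at most $(D+1)!$. We know of no analogous statement for approximate
representations that are defined only on a ball. The following problem
is a natural next step toward the Gap Conjecture.

\begin{ques}
Is it true that for every $K>0$, a finitely generated group with
$|B_S(R)|\le\exp\big((\log R)^K\big)$ for all large $R$ is virtually
nilpotent?
\end{ques}

Breuillard and Tointon~\cite{BT16} proved that $G$ is virtually
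nilpotent under the relative hypothesis $|B_S(R)|\le R^d|S|$, provided
that $R$ exceeds a threshold that depends only on $d$. This threshold
comes from~\cite{BGT12} and is ineffective. Our argument needs an
absolute bound on the volume, for instance in Lemma~\ref{lem:milnor}.

\begin{ques}
Is there a universal $C$ such that $G$ is virtually nilpotent whenever
$|B_S(R)|\le R^d|S|$ for some $d\ge1$ and $R\ge\exp(Cd^C)$?
\end{ques}

Finally, we do not expect Corollary~\ref{cor:walk} to be close to
optimal. Since the entropy of $X_t$ is at most $\log|B_S(t)|$, a
positive answer to the last question would imply the weak form of the
Gap Conjecture.

\begin{ques}
Is there $\gamma>0$ such that on every finitely generated group that is
not virtually nilpotent, the entropy of $X_t$ is at least $t^\gamma$
for all large $t$?
\end{ques}

\end{document}
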